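\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L_\lambda}
\newcommand{\db}{\bar\partial}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The Cauchy problem of the Ward hierarchy with square integrable data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We prove that the Ward equation in light-cone variables, and every higher flow of its hierarchy, is globally well posed in the critical space $L_2(\R^2)$. Nothing is assumed about the size of the potential or about its scattering data.

\section{Introduction}

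In light-cone variables, Ward's integrable chiral model \cite{W88} takes the form
\begin{equation}\label{E:ward}
\partial_x\partial_tQ=\partial_y^2Q+[\partial_yQ,\partial_xQ],\qquad Q:\R^3\to su(n).
\end{equation}
It is the first member of a hierarchy \cite{N88}, \cite{MS92}, \cite{DM}. Put $t_0=x$, $t_1=y$, $t_2=t$, add variables $t_3,\dots,t_d$, and write $\partial_k=\partial/\partial t_k$. The Lax system
\begin{equation}\label{E:lax}
(\partial_{k+1}-\lambda\partial_k)\Psi=(\partial_kQ)\Psi,\qquad 0\le k<d,
\end{equation}
has the compatibility conditions
\begin{equation}\label{E:hier}
\partial_j\partial_{k+1}Q-\partial_{j+1}\partial_kQ=[\partial_kQ,\partial_jQ],\qquad 0\le j,k<d.
\end{equation}
The Cauchy datum is the potential $u=\partial_xQ$ on the plane $t_2=\dots=t_d=0$. The $t_d$-flow linearizes to $\partial_x^{d-1}\partial_dQ=\partial_y^dQ$. Dilating all the variables preserves (\ref{E:hier}) and the $L_2$-norm of $u$, so $L_2$ is a critical space for every flow.

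Inverse scattering solves the Ward equation for small data by the work of Villarroel \cite{V90}, Fokas and Ioannidou \cite{FI01}, and Dai, Terng and Uhlenbeck \cite{DTU}. Wu \cite{Wu1} allowed large data whose eigenfunction has no poles. In \cite{Wu2}, the closest earlier work, this was combined with the soliton theory of Dai and Terng \cite{DT07} to allow finitely many non-real poles. There $Q(\cdot,\cdot,0)$ belongs to a class $\mathbb P_{\infty,k,1}$, $k\ge7$, contained in $W^{k,1}(\R^2)$.

For rough data, the published results we know of are local in time and concern the related monopole equation on a spacelike plane. For instance, Czubak \cite{Cz} and Bournaveas and Candy \cite{BC} reach $H^s$, $s>1/4$, the critical exponent being $s=0$. We know of no well-posedness result for the higher flows.

Our aim is to remove the hypotheses on poles, smoothness and decay from the existence theorem of \cite{Wu2}, for all the flows at once. Let $\HH=L_2(\R^2,su(n))$. Let $\PP_d$ be the space of real polynomials $f=t_2\lambda^2+\dots+t_d\lambda^d$, and $\PP=\bigcup_d\PP_d$. We identify the point $(t_0,\dots,t_d)$ with the polynomial $s=x+\lambda y+f$. Define real polynomials in $(\re\lambda,\im\lambda)$ by
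\begin{equation}\label{E:P}
Y_s=\frac{s(\lambda)-s(\bar\lambda)}{\lambda-\bar\lambda},\qquad X_s=s-\lambda Y_s,\qquad P_s=(X_s,Y_s).
\end{equation}
With $\db=\partial/\partial\bar\lambda$ and $dA$ the area element, consider
\begin{gather}
\db m_s=\alpha_sm_s\ \text{ on }\C,\qquad m_s(\infty)=I,\qquad \alpha_s=u(P_s)\,\db Y_s,\label{E:dbar}\\
Q(s)=\frac1\pi\int_\C\alpha_sm_s\,dA.\label{E:Q}
\end{gather}
For the Ward equation, $\alpha_s=t\,u(x-t|\lambda|^2,\,y+2t\re\lambda)$.

\begin{theorem}\label{T:main}
There is a unique family of maps $S_f:\HH\to\HH$, $f\in\PP$, with properties (a)--(c) below. It also satisfies (d) and (e).
\begin{enumerate}
\item[(a)] If $u$ is a Schwartz function and $d\ge2$, then (\ref{E:dbar}), (\ref{E:Q}) define a smooth solution of (\ref{E:hier}) on $\{t_d\neq0\}$, and $\partial_xQ(\cdot,\cdot,f)=S_fu$.
\item[(b)] $S_0$ is the identity, $S_{f_1}S_{f_2}=S_{f_1+f_2}$, and $\|S_fu\|_{L_2}=\|u\|_{L_2}$.
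\item[(c)] The map $(f,u)\mapsto S_fu$ is continuous from $\PP_d\times\HH$ to $\HH$. It is also sequentially continuous when both copies of $\HH$ carry the weak topology.
\item[(d)] For every $u\in\HH$, equation (\ref{E:ward}) has a solution in distributions on $\R^3$ with
\[
\partial_xQ(\cdot,\cdot,t)=S_{t\lambda^2}u,\qquad \operatorname*{ess\,sup}_x\iint|\partial_yQ|^2\,dy\,dt\le\|u\|_{L_2}^2 .
\]
\item[(e)] If $u=\partial_xQ_0$ with $Q_0\in W^{k+3,1}(\R^2,su(n))$ and $k\ge2$, then (\ref{E:Q}) is a classical solution of (\ref{E:ward}) with $\partial_xQ=S_{t\lambda^2}u$. The derivatives $\partial_x^i\partial_y^jQ$, $i+j\le k$, extend continuously to $\R^3$, and $Q(\cdot,\cdot,0)=Q_0$.
\end{enumerate}
\end{theorem}

Parts (b)--(d) are the main result. Part (e) shows that it gives a global classical solution for every datum in Wu's class, whatever the poles may be. As in \cite{KV}, well-posedness means that the solution map for smooth data has a unique continuous extension. We do not claim uniqueness among all distributional solutions. Nor do we claim the further $t$-derivatives, the uniform-in-time bounds or the decay stated in \cite{Wu2}.

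Equation (\ref{E:dbar}) adapts the Sparling equation of self-dual Yang--Mills theory \cite{Ne}, and the space $\mathcal Z$ of Section \ref{S:L2} is part of the twistor space used in \cite{MS92}. That a reality condition makes such problems solvable is also a known principle \cite{Z89}, \cite{Ma}, \cite{DTU}. The main work is the passage to $L_2$, where a bounded sequence of potentials may concentrate. An estimate that uses only the $L_2$-norm (Section \ref{S:apriori}) and Hartogs' theorem show that concentration does not affect the weak limit. Reversibility then turns weak continuity into strong continuity.

\section{The Cauchy problem with compactly supported data}\label{S:smooth}

We write $p=(x,y)$, $\LL=\partial_y-\lambda\partial_x$, $\langle\lambda\rangle=(1+|\lambda|^2)^{1/2}$, and $\HH_0=C_c^\infty(\R^2,su(n))$. For matrices, $\langle A,B\rangle=\re\tr A^*B$, $|A|$ is the associated norm, and $\|A\|$ is the operator norm. The Cauchy transform is
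\[
\mathcal CF(\lambda)=\frac1\pi\int_\C\frac{F(\mu)}{\lambda-\mu}\,dA(\mu).
\]

\begin{lemma}\label{L:dbar}
Let $\alpha\in L_{4/3}\cap L_4(\C,M_n)$ be trace free, with $\alpha(\bar\lambda)^*=-\alpha(\lambda)$. Then $\db m=\alpha m$ has a unique continuous solution with $m(\infty)=I$. It satisfies
\begin{equation}\label{E:real}
\det m=1,\qquad m(\bar\lambda)^*m(\lambda)=I,
\end{equation}
and it depends smoothly on $\alpha$ in the supremum norm.
\end{lemma}

\begin{proof}
Let $C_0$ be the space of continuous functions vanishing at infinity. By H\"older's inequality, $\mathcal C$ maps $L_{4/3}\cap L_4$ boundedly into $C_0$. Approximating $\alpha$ by test functions shows that $\psi\mapsto\mathcal C(\alpha\psi)$ is compact on $C_0$.

Suppose that a vector $\psi\in C_0$ solves $\db\psi=\alpha\psi$. Then $\psi(\bar\lambda)^*\psi(\lambda)$ is entire and vanishes at infinity, so $\psi=0$ on $\R$. On a small disc, the Neumann series gives an invertible matrix solution $m_0$, and $m_0^{-1}\psi$ is holomorphic. Hence a solution with a non-isolated zero vanishes identically, and $\psi=0$.

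The Fredholm alternative now gives existence, uniqueness and smooth dependence. The left sides in (\ref{E:real}) are entire, so Liouville's theorem applies.
\end{proof}

We collect the properties of the map $P_s$, for $s$ of degree $d\ge2$. We have $P_s=p+P_f$, $P_s(0)=p$, and $P_s(\bar\lambda)=P_s(\lambda)$. From $X_s+\lambda Y_s=s$ we get
\begin{equation}\label{E:geom}
\db X_s=-\lambda\,\db Y_s,\qquad |P_s(\lambda)|\ge|s(\lambda)|/\langle\lambda\rangle .
\end{equation}
Thus $P_s$ is proper, and its Jacobian is $4\im\lambda\,|\db Y_s|^2$. The preimages of a point $(x',y')$ are roots of $s-x'-\lambda y'$, so there are at most $d$ of them. The area formula gives
\begin{equation}\label{E:area}
\int_\C F(P_s)\,|\db Y_s|^2\,|\im\lambda|\,dA\le\frac d4\int_{\R^2}F\,dp\qquad(F\ge0).
\end{equation}
For $u\in\HH_0$, the coefficient $\alpha_s$ is smooth, has compact support, and satisfies the hypotheses of Lemma \ref{L:dbar}. By elliptic regularity, $m_s(\lambda)$ is smooth in $(s,\lambda)$ for $t_d\ne0$. We often drop the index $s$, and we write $q_k=\partial_kQ$.

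\begin{theorem}\label{T:smooth}
For $u\in\HH_0$, formula (\ref{E:Q}) gives an $su(n)$-valued solution of (\ref{E:hier}) on $\{t_d\ne0\}$. For $0\le k<d$,
\begin{gather}
(\partial_{k+1}-\lambda\partial_k)m=\bar\lambda^ku(P_s)\,m-m\,q_k,\label{E:mlax}\\
q_k=\delta_{k0}\,m(0)^{-1}u(p)\,m(0)+\frac1\pi\int_\C\mu^{k-1}m^{-1}(\partial_y\alpha)\,m\,dA(\mu).\label{E:qk}
\end{gather}
\end{theorem}

\begin{proof}
Near infinity $m$ is holomorphic and $m=I+Q/\lambda+O(\lambda^{-2})$. So $Q\in su(n)$ by (\ref{E:real}).

Put $D_k=\partial_{k+1}-\lambda\partial_k$ and $\beta_k=\bar\lambda^ku(P_s)$. By (\ref{E:P}), $D_kY_s=\bar\lambda^k$ and $D_kX_s=-\lambda\bar\lambda^k$. Together with (\ref{E:geom}) this gives
\[
D_k\,u(P_s)=\bar\lambda^k(\LL u)(P_s),\qquad \db\,u(P_s)=\db Y_s\,(\LL u)(P_s).
\]
Hence $D_k\alpha=\db\beta_k$. Since also $[\alpha,\beta_k]=0$, the function $m^{-1}(D_k-\beta_k)m$ is entire. It tends to $-q_k$ at infinity, which proves (\ref{E:mlax}). For large $\lambda$, (\ref{E:mlax}) says that $m^{-1}$ is an invertible solution of (\ref{E:lax}), and (\ref{E:hier}) follows.

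Let $J_k=m^{-1}\partial_km$. Differentiating (\ref{E:dbar}) gives $J_1=\mathcal C(m^{-1}(\partial_y\alpha)m)$. For large $\lambda$ we have $J_{k+1}=\lambda J_k-q_k$, and therefore
\[
J_1=\sum_{k=1}^{d-1}q_k\lambda^{-k}+O(\lambda^{-d}).
\]
Comparing coefficients proves (\ref{E:qk}) for $k\ge1$. For $k=0$, evaluate (\ref{E:mlax}) at $\lambda=0$.
\end{proof}

\section{Conservation of the $L_2$-norm}\label{S:cons}

In this section we fix $u\in\HH_0$ supported in $[-L,L]^2$, and $f=\sum_{k=2}^dc_k\lambda^k$ with $c_d\ne0$. We take $s=x+\lambda y+\tau f$ with $0<\tau\le1$. Constants may depend on $u$ and $f$. Note that
\begin{equation}\label{E:dY}
|\db Y_s(\mu)|\le C\tau\langle\mu\rangle^{d-2}.
\end{equation}

\begin{lemma}\label{L:tail}
Put
\[
\kappa_\Lambda=\sup_{p,\lambda}\int_{|\mu|>\Lambda}\frac{|\alpha_s(\mu)|}{|\lambda-\mu|}\,dA,\qquad
I_\Lambda(p)=\int_{|\mu|>\Lambda}\frac{|\partial_y\alpha_s(\mu)|}{|\mu|}\,dA .
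\]
Then $\kappa_\Lambda\to0$ and $\|I_\Lambda\|_{L_2}\to0$ as $\Lambda\to\infty$, uniformly in $\tau$. Moreover $\kappa_0\to0$ and $\|I_0\|_{L_2}\to0$ as $\tau\to0$.
\end{lemma}

\begin{proof}
By (\ref{E:geom}), $|\alpha_s|\le C|\mu|^{-1}|\nabla X_s|\,1_{\{|X_s|\le L\}}$. A polynomial $X$ of one variable and degree at most $d$ satisfies $\int|X'|1_{\{|X|\le L\}}\le2Ld$. Applying this on horizontal and vertical lines, we find that the integral of $|\nabla X_s|1_{\{|X_s|\le L\}}$ over a disc of radius $r$ is at most $Cr$. With (\ref{E:dY}) this gives, for $N\ge2$,
\[
\int_{N\le|\mu|\le2N,\ |\mu-\lambda|\le r}|\alpha_s|\,dA\le C\min(N^{d-2}r^2,\ r/N,\ 1).
\]
Divide by $r$ and sum over dyadic $r$, and then over dyadic $N$. The result is $\kappa_\Lambda\le C\Lambda^{-1}\log\Lambda$ for $\Lambda\ge2$.

Next, $\partial_y\alpha_s=(\partial_yu)(p+P_{\tau f})\,\db Y_{\tau f}$. By Minkowski's inequality and (\ref{E:dY}), the region $|\im\mu|\le|\mu|^{-d}$ contributes $O(\Lambda^{-2})$ to $\|I_\Lambda\|_{L_2}$. Let $W$ be the rest of $\{|\mu|>\Lambda\}$. We test its contribution against $\varphi\ge0$ with $\|\varphi\|_{L_2}=1$. The function $F(p')=\int\varphi(p)|\partial_yu|(p+p')\,dp$ satisfies $\|F\|_{L_2}\le\|\partial_yu\|_{L_1}$. By the Cauchy--Schwarz inequality and (\ref{E:area}),
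\[
\int_WF(P_{\tau f})\frac{|\db Y_{\tau f}|}{|\mu|}\,dA\le C\Big(\int_W\frac{dA}{|\mu|^2|\im\mu|}\Big)^{1/2}\le C\Big(\frac{\log\Lambda}\Lambda\Big)^{1/2}.
\]

Finally, by (\ref{E:dY}) the disc $|\mu|\le\Lambda$ contributes $O(\tau\Lambda^{d-1})$ to $\kappa_0$ and to $\|I_0\|_{L_2}$.
\end{proof}

\begin{theorem}\label{T:cons}
The function $v=\partial_xQ(\cdot,\cdot,f)$ belongs to $\HH$, and $\|v\|_{L_2}=\|u\|_{L_2}$. Also $\partial_xQ(\cdot,\cdot,\tau f)\to u$ in $\HH$ as $\tau\to0$, and
\begin{equation}\label{E:unif}
\sup_p\|m_{x+\lambda y+f}(\lambda)-I\|\to0\qquad\text{as }|\lambda|\to\infty .
\end{equation}
\end{theorem}

\begin{proof}
Suppose that $\alpha_s$ vanishes on $|\mu|\le\Lambda$ and that $\kappa_\Lambda\le1$. The Neumann series and (\ref{E:real}) then give
\begin{equation}\label{E:neu}
\sup_\lambda\|m_s^{\pm1}-I\|\le\kappa_\Lambda .
\end{equation}
For any fixed $\Lambda$, the vanishing holds when $|p|$ is large. For bounded $p$, the functions $m_{x+\lambda y+f}-I$ form a precompact subset of $C_0$. This proves (\ref{E:unif}). For small $\tau$ we may take $\Lambda=0$ in (\ref{E:neu}). Then (\ref{E:qk}) gives $|q_0-u|\le C\kappa_0|u|+CI_0$, so $q_0\to u$ in $\HH$ as $\tau\to0$.

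By (\ref{E:hier}), $\partial_xq_{j+1}=\partial_yq_j+[q_j,q_0]$. Since $\langle A,[B,C]\rangle$ is alternating on $su(n)$, it follows that
\[
\langle q_i,\partial_xq_{j+1}\rangle+\langle\partial_xq_{i+1},q_j\rangle=\partial_y\langle q_i,q_j\rangle .
\]
Summing over $i+j=k-1$ gives, for $2\le k\le d$,
\begin{equation}\label{E:law}
\partial_k|q_0|^2+\partial_x\sum_{i=1}^{k-1}\langle q_i,q_{k-i}\rangle=\partial_y\sum_{i=0}^{k-1}\langle q_i,q_{k-1-i}\rangle .
\end{equation}

Let $\chi_R(p)=\chi(x/R^d,y/R^{d-1})$, where $0\le\chi\le1$ is a test function equal to $1$ near the origin. Fix $\epsilon>0$. Let $\epsilon\le\tau\le1$, let $R$ be large, and let $p\in\operatorname{supp}\nabla\chi_R$. We claim that
\[
P_s(\mu)\in[-L,L]^2\quad\Longrightarrow\quad cR<|\mu|<CR,
\]
with constants depending on $\epsilon$. The upper bound follows from $|s(\mu)|\le2L\langle\mu\rangle$. The lower bound follows from $|X_f|\le C|\mu|^d$ and $|Y_f|\le C|\mu|^{d-1}$.

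So (\ref{E:neu}) applies at such $p$, and (\ref{E:qk}) gives $|q_i|\le CR^iI_{cR}(p)$ for $0\le i<d$. As $\partial_\tau=\sum c_k\partial_k$, (\ref{E:law}) yields
\[
\Big|\frac d{d\tau}\int\chi_R|q_0|^2\,dp\Big|\le C\|I_{cR}\|_{L_2}^2 .
\]
The right side tends to $0$ uniformly in $\tau\in[\epsilon,1]$. Hence $\|q_0\|_{L_2}$ is the same at $\tau=1$ and at $\tau=\epsilon$. Now let $\epsilon\to0$.
\end{proof}

\section{A priori estimates in terms of the $L_2$-norm}\label{S:apriori}

For $\lambda,\mu\in\C^+$ put
\[
g=\frac1{2\pi}\log\frac{|\mu-\bar\lambda|}{|\mu-\lambda|},\qquad K=\frac{\im\lambda}{|\mu-\lambda||\mu-\bar\lambda|}.
\]
Thus $g$ is the Green function of $\C^+$ and $|\partial_\mu g|=K/2\pi$. The inequality $\log r\le\frac12(r-1/r)$ for $r\ge1$ gives $g\le K\im\mu$.

For a nonzero vector $\psi$, let $\Pi(\psi)$ be the orthogonal projection onto $\C\psi$. A matrix is regarded here as a vector in $\C^{n^2}$. The next lemma is a form of the classical curvature identity for a holomorphic section.

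\begin{lemma}\label{L:green}
Let $\alpha$ in Lemma \ref{L:dbar} be a test function, and put
\[
\Omega(\lambda)=\int_{\C^+}\big(4g|\alpha|^2+K|\alpha|\big)\,dA(\mu).
\]
Then, for $\lambda\in\C^+$,
\[
\log\|m(\lambda)\|\le\Omega(\lambda),\qquad \int_{\C^+}g\,|\nabla\Pi(m)|^2\,dA\le2\,\Omega(\lambda).
\]
\end{lemma}

\begin{proof}
Let $\psi$ be a nowhere vanishing solution of $\db\psi=\alpha\psi$. Put $\gamma=\psi^*\db\psi/|\psi|^2$ and $\theta=\psi^*\partial\psi/|\psi|^2$. Then $|\gamma|\le|\alpha|$ and $\partial\log|\psi|^2=\theta+\bar\gamma$. Let $\perp$ denote the component orthogonal to $\psi$. Direct differentiation gives
\[
\db\theta-\partial\gamma=\frac{|(\partial\psi)^\perp|^2-|(\db\psi)^\perp|^2}{|\psi|^2},\qquad
|\nabla\Pi(\psi)|^2=4\,\frac{|(\partial\psi)^\perp|^2+|(\db\psi)^\perp|^2}{|\psi|^2}.
\]
Therefore
\[
\Delta\log|\psi|\ge4\re\partial\gamma+\tfrac12|\nabla\Pi(\psi)|^2-4|\alpha|^2 .
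\]
Take $\psi=m\xi$ with $\xi$ a unit vector, or $\psi=m/\sqrt n$. In both cases $|\psi|=1$ on $\R\cup\{\infty\}$, and $\psi$ is holomorphic near $\infty$. Green's formula and one integration by parts give
\[
\log|\psi(\lambda)|+\frac12\int_{\C^+}g\,|\nabla\Pi(\psi)|^2\,dA\le\Omega(\lambda).
\]
The first choice of $\psi$ proves the first claim. The second choice proves the second, because $\det m=1$ implies $|m|\ge\sqrt n$.
\end{proof}

From now on $B$ denotes an arbitrary translate of $[0,1]^2$, and $D_R$ is the disc $|\lambda-iR|<R/2$.

\begin{theorem}\label{T:apriori}
Let $u\in\HH_0$ and $0\neq f\in\PP_d$. Suppose that $\|u\|_{L_2}$ and the coefficients of $f$ are bounded by $M$. Put $m(p,\lambda)=m_{x+\lambda y+f}(\lambda)$. Then, for all $B$ and all $\epsilon>0$,
\begin{gather}
\int_B\log\|m(p,\lambda)\|\,dp\le A\langle\lambda\rangle^A(\im\lambda)^{1/2}\qquad(\lambda\in\C^+),\label{E:b1}\\
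\int_B\log\|m(p,\lambda)\|\,dp\le A_\epsilon\qquad(\im\lambda\ge\epsilon|\lambda|),\label{E:b2}\\
R^{-2}\int_{D_R}\int_B|\Pi(m)-\Pi(I)|\,dp\,dA\le\eta(R)\qquad(R\ge2).\label{E:b3}
\end{gather}
Here $\eta(R)\to0$ as $R\to\infty$. Apart from the indicated dependence on $\epsilon$, the constants $A$, $A_\epsilon$ and the function $\eta$ depend only on $n$, $d$, $M$.
\end{theorem}

\begin{proof}
Let $\rho(\mu)^2=\int_B|\alpha_s(\mu)|^2\,dp$. The bound $|\db Y_f|\le C\langle\mu\rangle^{d-2}$ and (\ref{E:area}) give
\begin{equation}\label{E:rho}
\rho\le C\langle\mu\rangle^{d-2},\qquad\int_{\C^+}\rho^2\im\mu\,dA\le C .
\end{equation}
The average of $\Omega(\lambda)$ over $p\in B$ is at most
\[
\omega(\lambda)=\int_{\C^+}(4g\rho^2+K\rho)\,dA .
\]

On $|\mu|\le4\langle\lambda\rangle$ the integrand is at most $C\langle\lambda\rangle^{2d-3}K$. The integral of $K$ over this set is at most $C\im\lambda\,\log(2+\langle\lambda\rangle/\im\lambda)$. On $|\mu|>4\langle\lambda\rangle$ we have $K\le C|\mu|^{-2}\im\lambda$, and
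\[
\int_{\C^+\cap\{|\mu|>4\}}|\mu|^{-2}(\rho+\rho^2\im\mu)\,dA\le C .
\]
To bound the term with $\rho$, use the first part of (\ref{E:rho}) where $\im\mu\le|\mu|^{-d}$, and Cauchy--Schwarz with the second part elsewhere. Hence $\omega\le C\langle\lambda\rangle^{2d}(\im\lambda)^{1/2}$. By Lemma \ref{L:green} this proves (\ref{E:b1}).

Now let $\im\lambda\ge\epsilon|\lambda|$, and let $R=|\lambda|$ be large. Where $|\mu-\lambda|\ge\frac12\im\lambda$ we have $K\le CR(R+|\mu|)^{-2}$. Elsewhere $K\le|\mu-\lambda|^{-1}$ and $\im\mu\ge cR$. Let
\[
E=\{\im\mu\le(R+|\mu|)^{-2d}\}\cup\{|\mu-\lambda|\le R^{-2d}\}.
\]
By the first part of (\ref{E:rho}), $E$ contributes $O(R^{-3})$ to $\omega$. Off $E$,
\[
\frac g{\im\mu}\le C\,\frac{\log R}R,\qquad\int_{\C^+\setminus E}\frac{K^2}{\im\mu}\,dA\le C\,\frac{\log R}R .
\]
The second part of (\ref{E:rho}) now gives
\begin{equation}\label{E:omega}
\omega(\lambda)\le C_\epsilon|\lambda|^{-1/3}.
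\end{equation}
Together with (\ref{E:b1}), this proves (\ref{E:b2}).

Finally, $g(iR,\cdot)\ge\frac1{2\pi}\log3$ on $D_R$. So for each $p$, Lemma \ref{L:green} and the Poincar\'e inequality bound the mean oscillation of $\Pi(m)$ on $D_R$ by $C\,\Omega(iR)^{1/2}$. The discs $D_R$ and $D_{2R}$ overlap in a fixed proportion of their areas, and $m(\infty)=I$. Hence
\[
R^{-2}\int_{D_R}|\Pi(m)-\Pi(I)|\,dA\le C\sum_{j\ge0}\Omega(i2^jR)^{1/2}.
\]
Integrating over $B$ and using (\ref{E:omega}) gives (\ref{E:b3}) with $\eta(R)=CR^{-1/6}$.
\end{proof}

\section{The Cauchy problem: Square integrable data}\label{S:L2}

Let $\mathcal Z=\R^2\times\C^+$, with complex coordinates $(w,\lambda)$, where $w=x+\lambda y$. A distribution on $\mathcal Z$ is holomorphic exactly when it is annihilated by $\LL$ and by $\db$, the latter taken at fixed $p$. The map
\[
\phi_f(p,\lambda)=(p+P_f(\lambda),\lambda)
\]
is the biholomorphism $(w,\lambda)\mapsto(w+f(\lambda),\lambda)$. Clearly $\phi_{f_1}\phi_{f_2}=\phi_{f_1+f_2}$.

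The operator $\LL$ has the fundamental solution $E_\lambda=i/(2\pi(x+\lambda y))$.

\begin{lemma}\label{L:frame}
There is $\epsilon_0=\epsilon_0(n)>0$ with the following property. Let $U\subset\R^2$ be a disc, $\delta>0$, $v\in\HH$, and $\int_U|v|^2\le\epsilon_0\delta$. Then for $\im\lambda>\delta$ the equation
\[
\Psi_v=I+E_\lambda*(1_Uv\Psi_v)
\]
has a unique solution in $L_{4n}(U)$. It is holomorphic in $\lambda$, its norm is bounded in terms of $U$ and $n$, and
\[
\LL\Psi_v=v\Psi_v,\qquad\det\Psi_v=1\qquad\text{on }U.
\]
If $v_j\rightharpoonup v$ and the $v_j$ satisfy the same smallness condition, then $\Psi_{v_j}\to\Psi_v$ in $L_4(U)$ for each $\lambda$.
\end{lemma}

\begin{proof}
The weak $L_2$-norm of $E_\lambda$ is $C(\im\lambda)^{-1/2}$. Put $1/r=1/2+1/(4n)$. By the weak Young inequality, the operator $\Psi\mapsto E_\lambda*(1_Uv\Psi)$ has norm at most $C\epsilon_0^{1/2}\le\frac12$ on $L_{4n}(U)$. So the Neumann series gives the solution, holomorphically in $\lambda$.

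Extend $\Psi_v$ to $\R^2$ by the equation. By the Calder\'on--Zygmund inequality, $\nabla\Psi_v\in L_r$. Since $1/r+(n-1)/(4n)<1$, the product rule applies to $\det\Psi_v$. This determinant is therefore entire in $w$, and it tends to $1$ at infinity.

For the last claim, the $\Psi_{v_j}$ are bounded in $W^{1,r}(U)$, hence precompact in $L_4(U)$. Every limit point solves the equation for $v$.
\end{proof}

We call such a $\Psi_v$ a \emph{frame} of $v$. Every $v\in\HH$ has a frame near every point of $\mathcal Z$. The inverse of a frame is its adjugate, which lies in $L_{4n/(n-1)}(U)$. By the product rule, two frames of $v$ differ by a holomorphic $SL(n,\C)$-valued right factor. So the following definition does not depend on the choice of frames.

\begin{definition}\label{D:link}
Let $u,v\in\HH$ and $f\in\PP$. An \emph{$f$-link from $u$ to $v$} is a measurable map $m:\mathcal Z\to SL(n,\C)$ with two properties.
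\begin{itemize}
\item Near every point of $\mathcal Z$, the function
\begin{equation}\label{E:h}
h=(\Psi_u\circ\phi_f)^{-1}\,m\,\Psi_v
\end{equation}
agrees almost everywhere with a holomorphic function.
\item There are $A$, $A_\epsilon$ and $\eta$, with $\eta(R)\to0$, such that (\ref{E:b1})--(\ref{E:b3}) hold for all $B$. Here (\ref{E:b1}) and (\ref{E:b2}) are required for almost every $\lambda$.
\end{itemize}
\end{definition}

\begin{lemma}\label{L:unique}
If there are $f$-links $m$ from $u$ to $v$ and $m'$ from $u$ to $v'$, then $v=v'$.
\end{lemma}

\begin{proof}
Let $G=m^{-1}m'$. Locally $G=\Psi_vh^{-1}h'\Psi_{v'}^{-1}$. Hence $G$ is a holomorphic function of $\lambda\in\C^+$ with values in $L_{2,\mathrm{loc}}(\R^2)$, and
\begin{equation}\label{E:G}
\LL G=vG-Gv'.
\end{equation}
Fix $B$ and put $\ell(\lambda)=\int_B\log\|G\|\,dp$. This function is continuous, subharmonic and nonnegative. Since $\|m^{-1}\|\le\|m\|^{n-1}$, it obeys bounds of the form (\ref{E:b1}) and (\ref{E:b2}).

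Thus $\ell$ vanishes on $\R$, grows at most polynomially, and is bounded in each sector $\im\lambda\ge\epsilon|\lambda|$. For small $\epsilon$, the Phragm\'en--Lindel\"of principle applies in the two remaining narrow sectors. So $\ell$ is bounded on $\C^+$, and therefore $\ell=0$.

A matrix with norm $1$ and determinant $1$ is unitary, and a holomorphic unitary matrix function is constant. Hence $G=G(p)$ is unitary and independent of $\lambda$. Right multiplication by $G$ is then unitary on $\C^{n^2}$, so
\[
|\Pi(m')-\Pi(G)|=|\Pi(m)-\Pi(I)|.
\]
By (\ref{E:b3}) for $m$ and $m'$, we get $\Pi(G)=\Pi(I)$. That is, $G$ is scalar. The trace of (\ref{E:G}) now gives $\LL G=0$, and then (\ref{E:G}) gives $v=v'$.
\end{proof}

\begin{lemma}\label{L:limit}
Let $u_j\rightharpoonup u$ and $v_j\rightharpoonup v$ in $\HH$, and let $f_j\to f$ in $\PP_d$. Suppose that $m_j$ is an $f_j$-link from $u_j$ to $v_j$, with $A$, $A_\epsilon$, $\eta$ independent of $j$. Then there is an $f$-link from $u$ to $v$ with the same $A$, $A_\epsilon$, $\eta$.
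\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that $|u_j|^2dp$ and $|v_j|^2dp$ converge weakly-$*$ to finite measures $\nu$ and $\nu'$. Call $(p,\lambda)\in\mathcal Z$ \emph{good} if
\[
\nu(\{p+P_f(\lambda)\})<\epsilon_0\im\lambda,\qquad\nu'(\{p\})<\epsilon_0\im\lambda .
\]
Only finitely many atoms have mass at least $\epsilon_0\delta$. So the bad points with $\im\lambda>\delta$ lie on finitely many complex curves $w=\sigma(\lambda)$, where each $\sigma$ is a polynomial. Moreover, there are no bad points when $\im\lambda$ is large.

Near a good point, Lemma \ref{L:frame} applies to $u$, $v$ and, for large $j$, to $u_j$, $v_j$, with discs and $\delta$ independent of $j$. Thus $\Psi_{u_j}\circ\phi_{f_j}\to\Psi_u\circ\phi_f$ and $\Psi_{v_j}\to\Psi_v$ locally in $L_4$. Let $h_j$ be the corresponding holomorphic functions (\ref{E:h}). By (\ref{E:b1}) and the bounds on the frames, the plurisubharmonic functions $\log\|h_j\|\ge0$ are locally bounded in $L_1$. Hence the $h_j$ are locally uniformly bounded.

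By Montel's theorem and a diagonal argument, a subsequence of $m_j$ converges almost everywhere to a map $m:\mathcal Z\to SL(n,\C)$. Its function $h$ is holomorphic near every good point. Fatou's lemma gives (\ref{E:b1})--(\ref{E:b3}) for $m$.

It remains to treat the bad points. Fix $\delta$. Let $\Gamma$ be one of the above curves over $\{\im\lambda>\delta\}$, with its finitely many intersections with the other curves removed. It is connected. Let $\Gamma'$ be the set of points of $\Gamma$ near which $h$ is holomorphic. This set is open in $\Gamma$, and it is nonempty because it contains the points with $\im\lambda$ large.

We check that $\Gamma'$ is closed in $\Gamma$. Near a limit point choose frames of $u$ and $v$, which exist although the frames of $u_j$ and $v_j$ need not converge there. With these frames, $h$ is holomorphic for $0<|w-\sigma(\lambda)|<r$ and $\lambda$ in a disc. Its Laurent coefficients of negative index are holomorphic in $\lambda$ and vanish on an open subset of the disc. So they vanish identically.

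Therefore $\Gamma'=\Gamma$. The intersection points are isolated, so they are removable by Hartogs' theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
\emph{Construction of $S_f$.} Let $u\in\HH_0$ and $f\ne0$, and let $v=\partial_xQ(\cdot,\cdot,f)$. By Theorem \ref{T:cons}, $\|v\|_{L_2}=\|u\|_{L_2}$. The frames of $u$ and $v$ are smooth, and by (\ref{E:geom}),
\[
\db(\Psi_u\circ\phi_f)=\alpha_s\,\Psi_u\circ\phi_f,\qquad\LL(\Psi_u\circ\phi_f)=u(P_s)\,\Psi_u\circ\phi_f .
\]
Combining this with (\ref{E:dbar}) and with (\ref{E:mlax}) for $k=0$, we see that (\ref{E:h}) is holomorphic. By Theorem \ref{T:apriori}, $m$ is an $f$-link from $u$ to $v$. For $f=0$ we take $v=u$ and $m=I$.

Now let $u\in\HH$. Approximate it by $u_j\in\HH_0$ with $\|u_j\|_{L_2}\le\|u\|_{L_2}$, and take a weak limit point $v$ of the corresponding $v_j$. Lemma \ref{L:limit} gives an $f$-link from $u$ to $v$, and Lemma \ref{L:unique} shows that this property determines $v$. We define $S_fu=v$. Then
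\begin{equation}\label{E:le}
\|S_fu\|_{L_2}\le\|u\|_{L_2},
\end{equation}
and the link can be chosen with the constants of Theorem \ref{T:apriori}.

\emph{Proof of (b) and (c).} Let $u_j\rightharpoonup u$ and $f_j\to f$ in $\PP_d$. By Lemmas \ref{L:limit} and \ref{L:unique}, every weak limit point of the bounded sequence $S_{f_j}u_j$ equals $S_fu$. This is the weak continuity in (c).

Let $u\in\HH_0$, and let $m$ be the explicit $f_2$-link from $u$ to $v=S_{f_2}u$. Let $m'$ be an $f_1$-link from $v$ to $S_{f_1}v$. We claim that $(m\circ\phi_{f_1})\,m'$ is an $(f_1+f_2)$-link from $u$ to $S_{f_1}v$.
\begin{itemize}
\item Its function (\ref{E:h}) is $(h\circ\phi_{f_1})\,h'$, which is holomorphic.
\item The bounds (\ref{E:b1}) and (\ref{E:b2}) hold because $\log\|\cdot\|$ is subadditive and $B+P_{f_1}(\lambda)$ is again a unit square.
\item The bound (\ref{E:b3}) follows from (\ref{E:unif}) and the inequality $|\Pi(Tm')-\Pi(m')|\le C\|T-I\|$ for $T$ near $I$.
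\end{itemize}
By Lemma \ref{L:unique}, $S_{f_1}S_{f_2}u=S_{f_1+f_2}u$. Weak continuity extends this identity to all $u\in\HH$. In particular $S_{-f}S_f$ is the identity, so equality holds in (\ref{E:le}). This proves (b).

If $u_j\to u$ strongly and $f_j\to f$, then $S_{f_j}u_j\rightharpoonup S_fu$ and the norms converge. So the convergence is strong, which completes (c).

\emph{Proof of (a).} By (\ref{E:geom}), $|P_s(\lambda)|\ge c|\lambda|^{d-1}$ for large $\lambda$, locally uniformly on $\{t_d\ne0\}$. Hence $u\mapsto\alpha_s$ is continuous from the Schwartz space to $C^\infty(\{t_d\ne0\},L_1\cap L_4)$. By Lemma \ref{L:dbar}, $Q$ is smooth and depends continuously on $u$. So (a) follows from the case $u\in\HH_0$ and from (c). Since the Schwartz functions are dense in $\HH$, properties (a)--(c) determine the family $S_f$.

\emph{Proof of (d).} Let first $u\in\HH_0$ be supported in $[-L,L]^2$. Put $a=\partial_xQ$ and $b=\partial_yQ$. For $t>0$, $Q$ vanishes unless
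\[
x\ge-L,\qquad|y|\le L+2\sqrt{t(x+L)}.
\]
For $k=2$, (\ref{E:law}) reads $\partial_t|a|^2+\partial_x|b|^2=2\partial_y\langle a,b\rangle$. Integrating over $x<x_0$, $t>0$, and using Theorem \ref{T:cons} at $t=0$, we get
\[
\int_0^\infty\!\!\int|b(x_0,y,t)|^2\,dy\,dt\le\int_{x<x_0}|u|^2\,dp .
\]
In the same way, the integral over $t<0$ is at most $\int_{x>x_0}|u|^2\,dp$. Since $a\in C(\R,\HH)$, the equations
\begin{equation}\label{E:ab}
\partial_ya=\partial_xb,\qquad\partial_ta=\partial_yb+[b,a]
\end{equation}
hold in distributions across $t=0$.

For general $u$, take $u_j\in\HH_0$ converging to $u$. By (c), $a_j\to a=S_{t\lambda^2}u$ in $\HH$, locally uniformly in $t$. A subsequence of $b_j$ converges weakly in $L_{2,\mathrm{loc}}(\R^3)$ to some $b$ obeying the bound in (d). Thus (\ref{E:ab}) passes to the limit. Its first equation provides $Q$ with $\partial_xQ=a$ and $\partial_yQ=b$, and its second is then (\ref{E:ward}).

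\emph{Proof of (e).} For $F\in W^{2,1}(\R^2)$ we have
\[
\|F\|_{L_\infty}+\int\sup_y|F|\,dx\le C\|F\|_{W^{2,1}}.
\]
Here $\alpha=t\,u(x-t|\lambda|^2,y+2t\re\lambda)$. So polar coordinates give, for $i+j\le k$,
\[
\|\partial_x^i\partial_y^j\alpha\|_{L_1(\C)}+|t|^{-1}\|\partial_x^i\partial_y^j\alpha\|_{L_\infty(\C)}\le C\|Q_0\|_{W^{k+3,1}}.
\]
By density of test functions, these derivatives are continuous on $\R^3$ with values in $L_{4/3}\cap L_4$, and they vanish at $t=0$. For $t\ne0$ they are also continuous with values in $L_1$. By Lemma \ref{L:dbar}, the function $Q-\frac1\pi\int\alpha\,dA$ and its derivatives $\partial_x^i\partial_y^j$ are continuous and vanish at $t=0$. For $\pm t>0$,
\[
\frac1\pi\int_\C\alpha\,dA=\pm\frac1\pi\int_\C(\partial_xQ_0)\big(x\mp|\mu|^2,\ y\pm2|t|^{1/2}\re\mu\big)\,dA(\mu).
\]
As $t\to0$ from either side, this tends to $Q_0$ locally uniformly, together with the same derivatives.

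Finally, approximate $Q_0$ by test functions in $W^{k+3,1}$. The corresponding solutions converge locally uniformly with these derivatives, and the data $\partial_xQ_0$ converge in $\HH$. Hence $\partial_xQ=S_{t\lambda^2}u$ and (\ref{E:ward}) holds. Its right side is continuous, so it holds classically.
\end{proof}

We end with two remarks that identify the solutions just constructed. First, if $u\in\HH_0$ is diagonal, then $m=\exp\mathcal C\alpha$. For $t>0$, formula (\ref{E:Q}) becomes Poisson's formula
\[
Q(x,y,t)=\frac1\pi\iint\frac{u(x',y')\,dx'\,dy'}{\sqrt{4t(x-x')-(y-y')^2}},
\]
where the integral is taken over the parabolic region in which the radicand is positive.

Second, for any $u\in\HH_0$, our $Q$ is the only classical solution of (\ref{E:ward}) on $t\ge0$ with datum $u$ that vanishes for $x\le-L$. Indeed, the difference $(a,b)$ of two solutions of (\ref{E:ab}) satisfies, on compact sets,
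\[
\partial_t|a|^2+\partial_x|b|^2-2\partial_y\langle a,b\rangle\le C(|a|^2+|b|^2).
\]
Multiply by $e^{-2C(x+t)}$ and integrate over the compact part of a backward light cone that lies in $\{x\ge-L,\ t\ge0\}$. The flux through the cone is nonnegative, so $a=b=0$.

\end{document}
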